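\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\stab}{stab}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\title{Stable isotopy of nearby Lagrangians via generating families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to the homotopy lifting property for generating families. If two closed exact Lagrangians in a cotangent bundle are generated by families with the same homogeneous behavior at infinity, then their products with $S^k\times S^1$ are Hamiltonian isotopic for all large $k$. In particular, a nearby Lagrangian is isotopic to the zero section in this stable sense if and only if it has a generating family quadratic at infinity. As an application, the cotangent bundle of a closed manifold contains only finitely many nearby Lagrangians up to stable isotopy, and the nearby Lagrangian conjecture holds stably for all manifolds of dimension at most three. The proof is an engulfing argument. It also shows that Lagrangian h-cobordism implies stable isotopy for closed exact Lagrangians in any Liouville manifold.
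\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

In this article we use generating families, which usually serve to obstruct Hamiltonian isotopies, to construct them. Let $M$ be a closed connected manifold. A \emph{nearby Lagrangian} is a closed, connected, exact, embedded Lagrangian $L\subset T^*M$. We call two closed Lagrangians $L_0,L_1$ in a symplectic manifold $X$ \emph{stably isotopic} if
\[
L_0\times S^k\times S^1\qquad\text{and}\qquad L_1\times S^k\times S^1
\]
are Hamiltonian isotopic in $X\times T^*(S^k\times S^1)$ for all sufficiently large $k$. Combining Theorem \ref{twisted} below with the known existence theory for generating families, we obtain the following.

\begin{corollary}\label{main}
Let $M$ be a closed connected manifold.
\begin{itemize}
\item[(a)] There are only finitely many stable isotopy classes of nearby Lagrangians in $T^*M$.
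\item[(b)] If $\dim M\leq 3$, or if $M$ is a homotopy sphere of dimension $5$, $6$ or $7$, then every nearby Lagrangian in $T^*M$ is stably isotopic to the zero section.
\item[(c)] If $M$ is a torus, then there is a single finite cover of $M$ over which every nearby Lagrangian in $T^*M$ becomes stably isotopic to the zero section.
\end{itemize}
\end{corollary}

\begin{remark}
Arnold's nearby Lagrangian conjecture predicted that every nearby Lagrangian is Hamiltonian isotopic to the zero section.
\begin{itemize}
\item[(i)] The conjecture was recently disproved in \cite{OAI}, by an example built from a nontrivial family of Waldhausen's tubes. Our results say that, stably, tubes give the only obstruction.
\item[(ii)] The conjecture holds for some surfaces, such as $S^2$ \cite{H12} and $T^2$ \cite{DGI16}. We know of no earlier isotopy or finiteness theorem, stable or not, for arbitrary nearby Lagrangians of dimension at least three.
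\item[(iii)] We stabilize by a closed manifold, and the obstructions coming from generating families survive this operation, see Theorem \ref{converse}. We do not remove the stabilization, and our lower bound on $k$ depends on the Lagrangians.
\end{itemize}
\end{remark}

To state the underlying theorems we fix a class of generating families. Let $f:U\times\bR^N\to\bR$ be a smooth function of $(x,w)$, where $U\subset M$ is open.

\begin{definition}
The family $f$ \emph{generates} $L\subset T^*M$ over $U$ if $\partial_wf\pitchfork0$ and the map $(x,w)\mapsto(x,\partial_xf)$ embeds $\{\partial_wf=0\}$ onto $L\cap T^*U$.
\end{definition}

\begin{definition}\label{asymptotic}
The family $f$ is \emph{asymptotically homogeneous} if $\partial_wf-\partial_wT_x=o(|w|)$ as $|w|\to\infty$, locally uniformly in $x$. Here $T_x:\bR^N\to\bR$ is a continuous family of $C^1$ functions, positively homogeneous of degree $2$, with no critical point other than the origin. The family is \emph{quadratic at infinity} if $U=M$ and $f$ agrees outside a compact set with a smooth family of nondegenerate quadratic forms.
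\end{definition}

We write $\stab^j(f)$ for the family $f(x,w)+|y|^2-|z|^2$, where $y,z\in\bR^j$ are new fibre variables.

\begin{theorem}\label{converse}
Let $L_0,L_1\subset T^*M$ be nearby Lagrangians, and let $f:M\times\bR^N\to\bR$ be an asymptotically homogeneous family generating $L_0$. The following are equivalent.
\begin{itemize}
\item[(1)] $L_1$ is generated by $\stab^j(f)+\ve$ for some $j$ and some compactly supported function $\ve$.
\item[(2)] $L_0$ and $L_1$ are stably isotopic.
\item[(3)] $L_0\times P$ and $L_1\times P$ are Hamiltonian isotopic in $T^*(M\times P)$ for some closed connected manifold $P$.
\end{itemize}
\end{theorem}

The implication $(3)\Rightarrow(1)$ is the homotopy lifting property, on which generating family invariants such as the Legendrian Turaev torsion of \'Alvarez-Gavela and Igusa \cite{AI} are based. The new implication is $(1)\Rightarrow(2)$. Taking $f$ to be a family of quadratic forms gives a converse to Sikorav's existence theorem \cite{Si87}.

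\begin{corollary}\label{gfqi}
A nearby Lagrangian is stably isotopic to the zero section if and only if it has a generating family quadratic at infinity.
\end{corollary}

To reach all nearby Lagrangians we use the twisted families of Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}.

\begin{definition}
A \emph{twisted family} over a compact manifold consists of a finite open cover $U_1,\dots,U_l$, integers $n_1\leq\dots\leq n_l$ and asymptotically homogeneous families $f_i:U_i\times\bR^{n_i}\to\bR$. Over $U_i\cap U_j$ with $i<j$ we require $f_j=f_i\oplus q_{ij}$, where $q_{ij}$ is a smooth family of nondegenerate quadratic forms in the last $n_j-n_i$ variables. A twisted family over $M$ generates $L$ if each $f_i$ generates $L$ over $U_i$.
\end{definition}

\begin{theorem}\label{twisted}
Suppose that the restrictions to $M\times 0$ and $M\times1$ of a twisted family over $M\times[0,1]$ generate nearby Lagrangians $L_0$ and $L_1$. Then $L_0$ and $L_1$ are stably isotopic.
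\end{theorem}

No transversality or embeddedness is assumed at intermediate times, so the hypothesis only compares the two families at infinity.

The method also applies outside cotangent bundles. By a Liouville manifold we mean the completion of a compact Liouville domain. A \emph{Lagrangian h-cobordism} between closed Lagrangians $L_0,L_1\subset X$ is an embedded Lagrangian $C\subset X\times T^*\bR$ which equals $L_0\times\bR$ over $(-\infty,-1]$, equals $L_1\times\bR$ over $[1,\infty)$, is compact over $[-1,1]$, and for which both inclusions $L_i\to C$ are homotopy equivalences.

\begin{theorem}\label{hcobordism}
Two closed exact Lagrangians in a Liouville manifold which are joined by a Lagrangian h-cobordism are stably isotopic.
\end{theorem}

\begin{problem}
Decide whether the factor $S^k\times S^1$ can be omitted in Corollary \ref{gfqi}.
\end{problem}

The deduction of Corollary \ref{main} uses the classifying space $B=B(\cT,\cQ)$ of twisted families of tubes, whose properties are recalled in Theorem \ref{tubes}. That theorem is not used anywhere else.

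\begin{proof}[Proof of Corollary \ref{main}]
For each nearby Lagrangian choose a twisted family of tube type which generates it, and take its class in $[M,B]$. By Theorems \ref{tubes} and \ref{twisted}, Lagrangians with the same class are stably isotopic. The zero section is generated by a fixed quadratic form, whose class is trivial.

The space $B$ is connected and has finite homotopy groups, so $[M,B]$ is finite. This proves (a). The groups $\pi_jB$ vanish for $j=1,2,3,5,6,7$, so $[M,B]$ is a point in the cases listed in (b).

For (c), the cover $x\mapsto dx$ of $T^n$ acts on $H^j(T^n;\pi_jB)$ as multiplication by $d^j$. Killing the obstructions one degree at a time, we see that every map $T^n\to B$ becomes null homotopic on the cover with $d=\prod_{j\leq n}|\pi_jB|$. The pullback of a twisted family for $L$ generates the preimage of $L$, and (c) follows.
\end{proof}

\subsection{Structure of the article}
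In Section \ref{sec:gf} we recall the results that we quote. We then reduce our theorems to one statement, Theorem \ref{slice}, about slices of Lagrangians in $X\times T^*\bR^N$.

In Section \ref{sec:engulfing} we prove the engulfing theorem. After increasing $N$, any compact set can be moved into a neighborhood of the slice by a Hamiltonian isotopy which preserves the Lagrangian.

In Section \ref{sec:concordance} we use engulfing to build an invertible Lagrangian concordance between $L_0\times S^k$ and $L_1\times S^k$. Wrapping it and its inverse around a circle gives the required isotopy.

Appendix \ref{ap} discusses earlier work and the origin of the ideas in the proof.

\section{Generating families}\label{sec:gf}

\subsection{Existence and homotopy lifting}
We quote three results. The first is the only Floer-theoretic input in our construction of isotopies.

\begin{theorem}[Abouzaid and Kragh \cite{AK18}]\label{equivalence}
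The projection $L\to M$ of a nearby Lagrangian is a homotopy equivalence.
\end{theorem}

The differential of an asymptotically homogeneous family over a closed manifold is bounded away from zero outside a compact set. Such a family is therefore a fibration at infinity in the sense of \cite[0.2.1]{EG98}, and \cite[Theorem 4.1.1]{EG98} gives the following.

\begin{theorem}[Homotopy lifting property]\label{lifting}
Let $f:M\times\bR^N\to\bR$ be asymptotically homogeneous and generate $L_0$. If $L_1$ is Hamiltonian isotopic to $L_0$, then $L_1$ is generated by $\stab^j(f)+\ve$ for some $j$ and some compactly supported $\ve$.
\end{theorem}

A twisted family is \emph{of tube type} if each of its asymptotic functions $T_x$ can be deformed to a nondegenerate quadratic form through functions as in Definition \ref{asymptotic}. Let $\cT$ be Waldhausen's stable space of tubes \cite{W82}, and let $B(\cT,\cQ)$ be the bar construction for the action on tubes of the monoid $\cQ$ of nondegenerate quadratic forms. Let $\cM_\infty$ be the homotopy fibre of the rigid tube map $BO\to\cT$. Equivalently, it is the homotopy fibre of the Hatcher--Waldhausen map $G/O\to\cH_\infty$ to the stable h-cobordism space of a point.

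\begin{theorem}\label{tubes}
Let $M$ be a closed connected manifold and put $B=B(\cT,\cQ)$.
\begin{itemize}
\item[(1)] Every nearby Lagrangian in $T^*M$ is generated by a twisted family of tube type.
\item[(2)] A twisted family of tube type has a class in $[M,B]$. Two families with the same class become, after stabilization and refinement of the covers, the ends of a twisted family over $M\times[0,1]$. The space $B$ is connected and $\pi_jB\cong\pi_{j-1}\cM_\infty$.
\item[(3)] The groups $\pi_j\cM_\infty$ are finite, and they vanish for $j=0,1,2,4,5,6$.
\end{itemize}
\end{theorem}

Parts (1) and (2) are due to Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}. We have stated them for the model of tubes by homogeneous functions, for which see \cite{AACK} and also \cite[Section 3]{AIS}. Part (3) is taken from Kragh \cite[Section 1 and Appendix B]{K18}, and rests on work of B\"okstedt \cite{B84} and Rognes \cite{R02}.

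\subsection{Lagrangians as slices}
Let $(X,\lambda_X)$ be a Liouville manifold with Liouville field $Z_X$. Fix a proper function $\rho_X:X\to[1,\infty)$ such that $d\rho_X(Z_X)=\rho_X$ outside a compact set. For $X=T^*M$ we use coordinates $(x,\xi)$, the form $\xi\,dx$, and $\rho_X=|\xi|$ at infinity.

Let $V=X\times T^*\bR^N$, with base coordinates $v$ and fibre coordinates $w$ on the second factor. Put
\[
\lambda_0=\lambda_X+\tfrac12(w\,dv-v\,dw),\qquad A=\{v=0\},\qquad V(r)=\{|v|<r\}.
\]
Note that $V(r)$ is unbounded in the $w$ directions.

\begin{definition}
A function $H:V\to\bR$ is \emph{mild} if $H$, $\partial_vH$, $\partial_wH$ and the Poisson bracket $\{H,\rho_X\}$ are bounded. An embedded Lagrangian $K\subset V$ without boundary is \emph{tame} if $v:K\to\bR^N$ is proper and $\lambda_0|_K=dH|_K$ for some mild $H$.
\end{definition}

Tameness is preserved by compactly supported Hamiltonian isotopies and by the rescalings $(v,w)\mapsto(cv,w/c)$.

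\begin{definition}
A tame Lagrangian $K$ has \emph{slice} $L\subset X$ if the following conditions hold.
\begin{itemize}
\item $K$ is transverse to $A$.
\item The projection $K\cap A\to X$ is an embedding with image $L$.
\item The inclusion $K\cap A\to K$ is a homotopy equivalence.
\end{itemize}
\end{definition}

\begin{theorem}[Slice theorem]\label{slice}
Let $K_0,K_1\subset V$ be tame Lagrangians with slices $L_0,L_1$. If a compactly supported Hamiltonian isotopy carries $K_0$ to $K_1$, then $L_0$ and $L_1$ are stably isotopic.
\end{theorem}

The proof occupies Sections \ref{sec:engulfing} and \ref{sec:concordance}. In the rest of this section we deduce the theorems of the introduction. We use the standard fact that the velocity of an isotopy $K_t$ of properly embedded Lagrangians is a closed $1$-form on $K_t$. If this form has a primitive, then any extension of the primitive which has a complete Hamiltonian flow generates the isotopy.

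\begin{proof}[Proof of Theorem \ref{hcobordism}]
Take $N=1$, and let $K_0$ and $K_1$ be the translates of the h-cobordism $C$ by $2$ and $-2$ in the $v$ direction. They are exact, because $L_0$ is exact and $L_0\to C$ is a homotopy equivalence. A primitive of $\lambda_0|_{K_i}$ is independent of $v$ on each end. It extends to a function on $V$ which is supported over a compact subset of $X\times\bR_w$ and is locally independent of $v$ for large $|v|$. So $K_i$ is tame, with slice $L_i$.

The translation is generated by a multiple of $w$, which vanishes on the ends of $C$. Multiplying this Hamiltonian by a large bump function does not change its restriction to the moving Lagrangian. Hence Theorem \ref{slice} applies.
\end{proof}

\subsection{From families to slices}
A family $f(x,w)$ determines the embedded Lagrangian
\[
\{\xi=\partial_xf,\ v=-\partial_wf\}\subset T^*M\times T^*\bR^N,
\]
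whose intersection with $A$ is the fibrewise critical set of $f$. For a twisted family we glue these Lagrangians by partial Legendre transforms.

\begin{proof}[Proof of Theorem \ref{twisted}]
Let $(U_i,n_i,f_i)$ be the twisted family over $M\times[0,1]$, with coordinates $(x,t)$. Put $N=n_l$, and regard $\bR^{n_i}$ as the first $n_i$ coordinates of $\bR^N$. On triple overlaps we have $q_{ik}=q_{ij}\oplus q_{jk}$. Fix a smooth function $b:\bR\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\smallskip
\textbf{(1) Normalization at infinity.} After shrinking the cover, the estimate in Definition \ref{asymptotic} is uniform, and there are $c,R_0>0$ with $|\partial_wf_i|\geq c|w|$ for $|w|\geq R_0$. Approximate the asymptotic function of $f_i$, in the $C^1$ norm on the unit sphere, by a homogeneous function $\widetilde T_i$ which is smooth in $(x,t,w)$ for $w\neq0$. Put
\[
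g_i=f_i+b(|w|/R)\,(\widetilde T_i-f_i).
\]
For a good approximation and large $R>R_0$ we have $|\partial_w(g_i-f_i)|\leq c|w|/2$.

Choose a partition of unity $\pi_i$ subordinate to the cover. Replace $U_j$ and $f_j$ by
\[
U_j\setminus\bigcup_{i>j}\supp\pi_i\qquad\text{and}\qquad\sum_{i\leq j}\pi_i\cdot(g_i\oplus q_{ij}),
\]
where $q_{jj}$ is the form in no variables. The new sets still cover, and $\sum_{i\leq j}\pi_i=1$ on the $j$-th one. The new functions are related by the same $q_{ij}$, agree with the old ones for $|w|\leq R$, and satisfy $|\partial_wf_j|\geq c|w|/2$ for $|w|\geq R_0$. So the two ends still generate $L_0$ and $L_1$.

Each $g_i$ is homogeneous for large $|w|$. Consequently, uniformly over compact subsets of $U_i$, the function
\[
\varphi=f_i-\tfrac12\,w\cdot\partial_wf_i
\]
and its first derivatives are bounded, and
\begin{equation}\label{growth}
\partial_tf_i=O(1+|w|^2),\qquad \partial_w\partial_tf_i=O(1+|w|).
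\end{equation}
Adding a quadratic form to $f_i$ does not change $\varphi$. So $\varphi$ is globally defined on $M\times[0,1]\times\bR^N$, and for each $t$ it is a mild function on $V=T^*M\times T^*\bR^N$.

\smallskip
\textbf{(2) The Lagrangians.} Choose functions $\chi_i:M\times[0,1]\to[0,1]$ supported in $U_i$ such that the interiors $O_i$ of the sets $\{\chi_i=1\}$ cover. For $1\leq a\leq N$ put
\[
c_a=1-\prod_{j:\,n_j\geq a}(1-\chi_j).
\]
Write $q_{ij}(w)=\frac12w\cdot Q_{ij}w$. At a point of $O_i$, let $k\geq i$ be the largest index such that the point lies in $\supp\chi_k$, and define a square matrix of size $N-n_i$ by
\[
B_i=(\Delta\, Q_{ik}^{-1})\oplus0,\qquad \Delta=\operatorname{diag}(c_a)_{n_i<a\leq n_k}.
\]
If $c_a\neq c_{a+1}$ with $n_i<a<n_k$, then $a=n_j$ for some $j$ with $\chi_j\neq0$, and so $Q_{ik}=Q_{ij}\oplus Q_{jk}$. Hence $\Delta$ commutes with $Q_{ik}$, and $B_i$ is symmetric. The formula remains valid near the given point with the same $k$, so $B_i$ is smooth. On $O_i\cap O_j$ with $i<j$ we have $B_i=Q_{ij}^{-1}\oplus B_j$.

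Over $O_i$ split the coordinates as $v=(v',v'')$ and $w=(w',w'')$, with $v',w'\in\bR^{n_i}$. Set
\[
S_i=f_i(x,t,w')-\tfrac12\,v''\cdot B_i(x,t)v'',\qquad
K_t=\{\xi=\partial_xS_i,\ v'=-\partial_{w'}S_i,\ w''=\partial_{v''}S_i\}.
\]
The critical value in $w$ of $\frac12w\cdot Qw+v\cdot w$ is $-\frac12v\cdot Q^{-1}v$. It follows that these descriptions of $K_t$ agree on overlaps, and that the restrictions of the functions $\partial_tS_i$ to $K_t$ agree too.

Thus $K_t\subset V$ is an embedded Lagrangian which fibres over $M$ with fibre $\bR^N$. Direct substitution gives $\lambda_0|_{K_t}=d\varphi|_{K_t}$. There is a constant $C$ such that
\begin{equation}\label{cone}
|w|\leq C(1+|v|)\quad\text{on every }K_t.
\end{equation}
So $K_t$ is tame. In $K_t$ the equation $v=0$ reads $v''=0$, $\partial_{w'}f_i=0$. Together with Theorem \ref{equivalence}, this shows that $K_0$ and $K_1$ have slices $L_0$ and $L_1$.

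\smallskip
\textbf{(3) The isotopy.} Patch the functions $\partial_tS_i$ by a partition of unity on $M\times[0,1]$. With the appropriate overall sign, the result is a Hamiltonian $G_t(x,v,w)$ whose restriction to $K_t$ is a primitive of the velocity. Put $z=(v,w)$. By \eqref{growth} we have $G_t=O(1+|z|^2)$ and $\partial_zG_t=O(1+|z|)$. Since $G_t$ does not depend on $\xi$, its flow $\Psi_t$ is complete. Hence $\Psi_t(K_0)=K_t$.

For small $\delta>0$ let
\[
\sigma=b\Big(\frac{|v|}{\delta\sqrt{1+|w|^2}}\Big).
\]
This function vanishes near $A$. By \eqref{cone} it equals $1$ near $K_t\cap\{|v|\geq1\}$. Since $\partial_z\sigma=O((1+|z|)^{-1})$, the Hamiltonian $\sigma G_t$ obeys the same estimates as $G_t$. Its flow $\Theta_t$ is complete and is the identity near $A$.

The Hamiltonian of $\Theta_t^{-1}\Psi_t$ is $((1-\sigma)G_t)\circ\Theta_t$. Its restriction to the moving Lagrangian $\Theta_t^{-1}(K_t)$ has compact support. So $K_0$ and $\Theta_1^{-1}(K_1)$ are related by a compactly supported Hamiltonian isotopy. The latter Lagrangian is therefore tame, and it still has slice $L_1$. Theorem \ref{slice} completes the proof.
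\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
For $(1)\Rightarrow(2)$ apply Theorem \ref{twisted} to $\stab^j(f)+t\ve$. The implication $(2)\Rightarrow(3)$ is clear. Given (3), apply Theorem \ref{lifting} to the pullback of $f$ to $M\times P$. We obtain a family $\stab^j(f)+\ve$ generating $L_1\times P$. Its fibrewise critical set submerges onto $P$, so its restriction to $M\times\{p\}$ generates $L_1$.
\end{proof}

\section{Engulfing}\label{sec:engulfing}

\subsection{Straight Lagrangians}
We call a tame Lagrangian $K$ with slice $L$ \emph{straight} if it agrees with $L\times\bR^N\times\{w=0\}$ in $V(4)$.

\begin{lemma}\label{straight}
A tame Lagrangian with slice $L$ becomes straight, with the same slice, after a compactly supported Hamiltonian isotopy followed by any sufficiently large rescaling $(v,w)\mapsto(cv,w/c)$.
\end{lemma}

\begin{proof}
By properness and transversality, there is a small ball $D$ around $0$ over which $v:K\to\bR^N$ is a submersion whose fibres embed in $X$. Choose a smooth homotopy of maps $\beta_t:\bR^N\to\bR^N$ which fix $0$, send $D$ to itself and equal the identity outside a smaller ball, with $\beta_0=\mathrm{id}$ and $\beta_1=0$ near $0$. Put
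\[
K_t=\big\{\big(y,\ v,\ (d\beta_t)_v^*\,w\big)\ :\ y\in X,\ (y,\beta_t(v),w)\in K\big\}.
\]
These are embedded Lagrangians with slice $L$. Up to sign, their velocity is the differential of the compactly supported function $w\cdot\partial_t\beta_t(v)$. Finally, $K_1$ agrees with $L\times\bR^N\times\{0\}$ for small $|v|$.
\end{proof}

For the rest of this section $K$ is straight with slice $L$. Put $\rho=\rho_X+|v|^2+|w|^2$.

\begin{lemma}\label{liouville}
There is a primitive $\lambda$ of the symplectic form of $V$, with Liouville field $Z$, such that:
\begin{itemize}
\item[(a)] $\lambda|_K=0$.
\item[(b)] On $V(3)$ we have $\lambda=\lambda_L+\frac12(w\,dv-v\,dw)$, where $\lambda_L$ is a $1$-form on $X$.
\item[(c)] $d\rho(Z)=\rho+O(\rho^{1/2})$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be mild with $dH|_K=\lambda_0|_K$. On $K\cap V(4)$ it is independent of $v$, so it is a function on $L$. Extend this to a compactly supported function $h$ on $X$. Let $\chi(v)$ be supported in $\{|v|<4\}$ and equal to $1$ for $|v|\leq3$. Then $H'=(1-\chi)H+\chi h$ is mild and agrees with $H$ on $K$.

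The form $\lambda=\lambda_0-dH'$ satisfies (a), and it satisfies (b) with $\lambda_L=\lambda_X-dh$. The derivative of $\rho$ along the Liouville field of $\lambda_0$ is $\rho+O(1)$, and mildness gives $\{H',\rho\}=O(\rho^{1/2})$. This proves (c).
\end{proof}

By (a), the field $Z$ is tangent to $K$. By (c), it is complete, and its backward flow maps every sufficiently large sublevel set of $\rho$ into itself. We need no other information about its dynamics.

\subsection{Engulfing in high codimension}
For $m\geq0$ put
\[
V^m=V\times T^*\bR^m=X\times T^*\bR^{N+m},\qquad K^m=K\times\bR^m.
\]
Let $(\hat v,\hat w)$ be the coordinates of $T^*\bR^{N+m}$, and let $A^m=\{\hat v=0\}$ and $V^m(r)=\{|\hat v|<r\}$. We regard $V$ as the submanifold $V\times\{0\}$ of $V^m$.

Call a Hamiltonian isotopy of $V^m$ \emph{admissible} if its Hamiltonians vanish on $K^m$ and are supported in a compact subset of $V^m\setminus A^m$. Such an isotopy preserves $K^m$. It extends to an admissible isotopy of $V^{m+1}$: multiply the Hamiltonians by a bump function on $T^*\bR$ equal to $1$ near the origin.

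Fix an embedding $\jmath$ of $V$ into the unit sphere of $\bR^d$, where $d=2\dim V+2$. It lets us turn homotopies into isotopies.

\begin{lemma}\label{graph}
Let $Q\subset V$ be a compact submanifold, $e:Q\to Q'$ an embedding and $\sigma:Q\to[0,1]$ a smooth function. Let $e':Q\to Q'$ be a smooth map which agrees with $e$ outside a compact subset of the interior of $\{\sigma=1\}$. Then $(e',\ve\sigma\jmath):Q\to Q'\times\bR^d$ is an embedding for every $\ve>0$.
\end{lemma}

\begin{proof}
Near each point one of the two components is an immersion. Two points with the same image have the same value of $\sigma$. If this value is $1$ they have the same image under $\jmath$, and otherwise they have the same image under $e$.
\end{proof}

\begin{lemma}\label{spine}
Let $m\geq2d+1$. For every compact set $U\subset V$ there is an admissible isotopy $g_t$ of $V^m$ with $g_1(U)\subset V^m(2)$.
\end{lemma}

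\begin{proof}
We may assume that $m=2d+1$ and that $U$ is a compact submanifold of codimension zero. We first move $U\cap K$ inside the Lagrangian, and then move the rest of $U$ in its complement.

\smallskip
\textbf{(1) The part in $K$.} Let $Q\subset K$ be a compact submanifold of codimension zero containing $K\cap U$ and $K\cap\{|v|\leq1\}$. The latter set is $L\times D^N$. It is a strong deformation retract of $K$, because $L\to K$ is a homotopy equivalence. So there is a smooth homotopy $c_t:Q\to K$, stationary on $K\cap V(\frac12)$, from the inclusion to a map into $V(\frac32)$.

Let $\sigma:Q\to[0,1]$ vanish near $L$ and equal $1$ outside $V(\frac14)$. Consider in succession the two families
\[
u\mapsto\big(u,\ t\ve\sigma(u)\jmath(u)\big),\qquad u\mapsto\big(c_t(u),\ \ve\sigma(u)\jmath(u)\big),\qquad 0\leq t\leq1.
\]
By Lemma \ref{graph} they form an isotopy of embeddings $Q\to K^d$. It is stationary near $K^d\cap A^d=L\times\{0\}$, and for small $\ve$ it ends in $V^d(2)$.

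Extend its velocity to a compactly supported time-dependent vector field on $K^d\setminus A^d$. In a Weinstein neighborhood of $K^d$, take the corresponding fibrewise linear Hamiltonian and cut it off. This gives an admissible isotopy of $V^d$. Let $e:U\to V^d$ be the restriction of its final map, and put $F=U\cap(K\cup A)$. Then
\[
e^{-1}(K^d\cup A^d)=F,\qquad e(F)\subset V^d(2).
\]

\smallskip
\textbf{(2) The rest of $U$.} Choose new functions $\tau,\sigma:U\to[0,1]$, both vanishing near $F$. We require that $\tau=1$ wherever $e(u)\notin V^d(2)$, and that $\sigma=1$ near $\supp\tau$. Let $e_t(u)$ be obtained from $e(u)$ by multiplying its coordinate $\hat v$ by $1-t\tau(u)$. Then $e_1(U)\subset V^d(2)$.

The maps $e_t$ need not be symplectic or injective, and they may meet $K^d\cup A^d$ away from $F$. We correct all three defects with the remaining coordinates. Let $\theta$ be a primitive of the symplectic form of $V^d$. Since $\jmath$ is an immersion, we can write
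\[
e^*\theta-e_t^*\theta=a_t\cdot d\jmath
\]
for a smooth family $a_t:U\to\bR^d$, supported in $\supp\tau$, with $a_0=0$. Write points of $V^m=V^d\times T^*\bR^d\times T^*\bR$ as $(\,\cdot\,;v',w';v'',w'')$. Let $E_t:U\to V^m$ run in succession through the two families
\[
\big(e;\ t\ve\sigma\jmath,\ 0;\ 0,\ t\sigma\big),\qquad
\big(e_t;\ \ve\sigma\jmath,\ a_t/\ve;\ 0,\ \sigma\big),\qquad 0\leq t\leq1.
\]
These are embeddings by Lemma \ref{graph}. For small $\ve$ the last one has image in $V^m(2)$. The primitive $\hat\theta=\theta+w'dv'+w''dv''$ satisfies $E_t^*\hat\theta=e^*\theta$ at all times.

In the first family only points of $\supp\sigma$ move. Their images avoid $K^m\cup A^m$, because $e(\supp\sigma)$ avoids $K^d\cup A^d$. In the second family only points of $\supp\tau$ move. Their images have $w''=1$ and $v'\neq0$, so they too avoid $K^m\cup A^m$.

Let $Y_t$ be the velocity of $E_t$. Differentiating $E_t^*\hat\theta=e^*\theta$ gives
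\[
E_t^*(\iota_{Y_t}d\hat\theta)=-d\big(\hat\theta(Y_t)\big).
\]
So the value $\hat\theta(Y_t)$ and the covector $-\iota_{Y_t}d\hat\theta$ form the $1$-jet of a function along $E_t(U)$. This jet vanishes where $Y_t$ does. We realize it by a function which is affine on the fibres of a tubular neighborhood, and cut off close to the image of the moving part. The resulting Hamiltonian has compact support disjoint from $K^m\cup A^m$, and its flow extends $E_t$. Performing this isotopy after that of step (1) proves the lemma.
\end{proof}

\subsection{Engulfing compact sets}
Lemma \ref{spine} only moves a thin neighborhood of $U$ in $V^m$. To move an arbitrary compact set we shrink it with one Liouville flow, apply the lemma, and expand it with a second Liouville flow which preserves $V^m(2)$.

\begin{theorem}[Engulfing]\label{engulfing}
Let $K\subset V$ be straight and let $m\geq2d+1$. For every compact set $Y\subset V^m$ there is a compactly supported Hamiltonian isotopy $h_t$ of $V^m$, whose Hamiltonians vanish on $K^m\cup V^m(1)$, such that $h_1(Y)\subset V^m(2)$.
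\end{theorem}

\begin{proof}
Let $\hat\lambda$ be the sum of the form $\lambda$ of Lemma \ref{liouville} and the radial Liouville form of $T^*\bR^m$. It vanishes on $K^m$, and on $V^m(3)$ it equals $\lambda_L+\frac12(\hat w\,d\hat v-\hat v\,d\hat w)$. Choose $\chi$ supported in $(1,3)$ and equal to $1$ near $2$, and put
\[
G=\tfrac12\,\chi(|\hat v|)\,\hat w\cdot\hat v,\qquad \mu=\hat\lambda+dG.
\]
Since $K$ is straight, $G$ vanishes on $K^m$, and so does $\mu$.

Let $\phi^s$ and $\psi^s$ be the Liouville flows of $\hat\lambda$ and $\mu$. Along either flow the proper function $\hat\rho=\rho_X+|\hat v|^2+|\hat w|^2$ has derivative $O(\hat\rho)$. So both flows are complete, and both preserve $K^m$. Near $\{|\hat v|=2\}$ we have $\mu=\lambda_L+\hat w\,d\hat v$, whose Liouville field does not move $\hat v$. Hence $\psi^s$ preserves $V^m(2)$. On $V^m(1)$ the two forms agree, and for $s\geq0$ we have
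\begin{equation}\label{shrink}
\psi^{-s}\big(V^m(1)\big)=V^m(e^{-s/2}).
\end{equation}

Choose a backward invariant sublevel set $U$ of $\rho$ which contains the projection of $Y$ to $V$. Let $g_t$ be given by Lemma \ref{spine}. There is a $\delta>0$ such that $g_1(U\times D^{2m}_\delta)\subset V^m(2)$ and the Hamiltonians of $g_t$ vanish on $V^m(\delta)$. Choose $S$ so large that
\[
\phi^{-S}(Y)\subset U\times D^{2m}_\delta\qquad\text{and}\qquad e^{-S/2}<\delta.
\]
Starting at the identity, follow the two paths
\[
\psi^s\circ\phi^{-s}\quad(0\leq s\leq S),\qquad \psi^S\circ g_t\circ\phi^{-S}\quad(0\leq t\leq1).
\]
The conformal factors cancel, so these maps are symplectic. The last one sends $Y$ into $V^m(2)$.

Up to sign, the first path has Hamiltonian $e^s\,G\circ\psi^{-s}$. The second has Hamiltonian $e^S\,H_t\circ\psi^{-S}$, where $H_t$ generates $g_t$. Both vanish on $K^m$, and by \eqref{shrink} both vanish on $V^m(1)$. It remains to multiply them by a bump function equal to $1$ near the trace of $Y$.
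\end{proof}

\begin{remark}
The set $U$ depends on $Y$, but the number $m$ does not. This uniformity lets us apply Theorem \ref{engulfing} repeatedly in the next section without stabilizing again.
\end{remark}

\section{Invertible concordances}\label{sec:concordance}

\subsection{Compressible Lagrangians}
Let $X'$ be a symplectic manifold, and let $(r,p)$ be the coordinates of $T^*\bR$. In this section $\simeq$ denotes compactly supported Hamiltonian isotopy.

\begin{definition}
A \emph{collared Lagrangian} with base $\Lambda$ is a properly embedded Lagrangian $C\subset X'\times T^*\bR$ which equals $\Lambda\times\bR$ over $\{r<c\}$ for some $c$. Here $\Lambda\subset X'$ is a closed Lagrangian. It is a \emph{concordance} from $\Lambda$ to $\Lambda'$ if moreover $r|_C$ is proper and $C$ equals $\Lambda'\times\bR$ for large $r$.
\end{definition}

We impose no condition on the topology of a concordance. If $D$ is a concordance which ends at the base of $C$, we write $DC$ for their concatenation, with $D$ on the left. Hamiltonians of the form $u(r)p$, and their cutoffs, vanish on cylinders $\Lambda\times\bR$. So the positions of the pieces do not matter up to $\simeq$. In particular concordances up to $\simeq$ form a category, in which the identity $1_\Lambda$ is the cylinder.

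\begin{definition}
A collared Lagrangian $C$, cylindrical over $\{r<c\}$, is \emph{compressible} if the following holds for all $b<a<c$. Every compact set can be moved into $\{r<a\}$ by a Hamiltonian isotopy which preserves $C$ and has compact support in $\{r>b\}$.
\end{definition}

We record three elementary properties.
\begin{itemize}
\item[(i)] It suffices to check the condition for one pair $b<a$. The other cases follow by conjugating with the cotangent lift of a diffeomorphism of $\bR$ supported in the cylindrical range.
\item[(ii)] Compressibility is preserved by translations in $r$, and by symplectomorphisms which are the identity for $r\ll0$. This also follows by conjugation.
\item[(iii)] Cylinders are compressible, by means of cutoffs of the Hamiltonians $u(r)p$.
\end{itemize}

\begin{lemma}\label{factor}
Let $C_0,C_1$ be compressible, with bases $\Lambda_0,\Lambda_1$. Suppose that over each half-line $\{r\geq a\}$ they agree outside a compact set. Then $C_0\simeq DC_1$ for a compressible concordance $D$ from $\Lambda_0$ to $\Lambda_1$.
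\end{lemma}

\begin{proof}
After a translation, both Lagrangians are cylindrical over $\{r<4\}$. Let $Y$ be a compact set outside of which they agree over $\{r\geq0\}$. Choose a Hamiltonian isotopy $h_t$, compactly supported in $\{r>0\}$, which preserves $C_1$ and moves $Y$ into $\{r<1\}$.

The Lagrangian $C'=h_1(C_0)$ equals $\Lambda_0\times\bR$ over $\{r\leq0\}$ and equals $C_1$ over $\{r\geq1\}$. Let $D$ agree with $C'$ over $\{r\leq3\}$ and with $\Lambda_1\times\bR$ over $\{r\geq1\}$. Then $D$ is a concordance and $C_0\simeq C'=DC_1$.

It remains to show that $D$ is compressible. We take $(b,a)=(-2,-1)$. Let $Y_1$ be compact. Since $D$ is cylindrical over $\{r\geq1\}$, a preliminary isotopy as in (iii) lets us assume that $Y_1\subset\{r<2\}$. By (ii), $C'$ is compressible. So there is a Hamiltonian isotopy $k_t$ which preserves $C'$, moves $Y_1$ into $\{r<-1\}$, and is supported in a compact set $Y_2\subset\{r>-2\}$.

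We now compress this isotopy itself. Since $C_1$ is compressible, there is a symplectomorphism $\ell$ supported in $\{r>2\}$ which preserves $C_1$ and sends $Y_2$ into $\{r<3\}$. It also preserves $C'$, which equals $C_1$ on its support. The Hamiltonian isotopy $\ell k_t\ell^{-1}$ preserves $C'$ and is supported in $\{-2<r<3\}$, so it preserves $D$. As $\ell$ fixes both $Y_1$ and $k_1(Y_1)$, this isotopy moves $Y_1$ into $\{r<-1\}$.
\end{proof}

\subsection{From concordance to isotopy}

\begin{lemma}\label{invertible}
A compressible concordance $D$ from $\Lambda_0$ to $\Lambda_1$ is invertible: there is a concordance $D'$ with $D'D\simeq1_{\Lambda_1}$ and $DD'\simeq1_{\Lambda_0}$.
\end{lemma}

\begin{proof}
Lemma \ref{factor}, applied to $1_{\Lambda_1}$ and $D$, gives a compressible concordance $D'$ with $D'D\simeq1_{\Lambda_1}$. Applied to $1_{\Lambda_0}$ and $D'$, it gives $D''$ with $D''D'\simeq1_{\Lambda_0}$. Therefore
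\[
DD'\simeq D''D'DD'\simeq D''D'\simeq1_{\Lambda_0}.\qedhere
\]
\end{proof}

\begin{lemma}\label{circle}
If there is an invertible concordance from $\Lambda_0$ to $\Lambda_1$, then $\Lambda_0\times S^1$ and $\Lambda_1\times S^1$ are Hamiltonian isotopic in $X'\times T^*S^1$.
\end{lemma}

\begin{proof}
Let $E$ be a concordance from $\Lambda$ to itself. Choose an interval containing its noncylindrical part, and an orientation preserving embedding of this interval in $S^1$. Insert $E$ into $\Lambda\times S^1$ by the cotangent lift, and call the resulting closed Lagrangian $\widehat E$.

Isotopies of $S^1$ lift to Hamiltonian isotopies of $T^*S^1$, and Hamiltonians supported over the interval extend by zero. So the Hamiltonian isotopy class of $\widehat E$ depends only on the class of $E$. If $D'$ is inverse to $D$, then $\widehat{DD'}$ and $\widehat{D'D}$ differ by an isotopy of the circle. Hence
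\[
\Lambda_0\times S^1\simeq\widehat{DD'}\simeq\widehat{D'D}\simeq\Lambda_1\times S^1.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{slice}]
By Lemma \ref{straight}, with a common rescaling, we may assume that $K_0$ and $K_1$ are both straight. Let $H_t$ be a compactly supported Hamiltonian on $V$ whose time one map sends $K_0$ to $K_1$. Fix any $m\geq2d+1$ and put $k=N+m-1$.

The Lagrangians $K_0^m$ and $K_1^m$ may differ on a noncompact set, which we correct as follows. Let $(v',w')$ be the coordinates of $T^*\bR^m$. Let $\chi(v')$ vanish for $|v'|\leq4$ and equal $1$ for $|v'|\geq5$. The flow of $\chi H_t$ on $V^m$ is complete, since it fixes $v'$ and moves $w'$ with bounded speed. Its time one map $\Theta$ is the identity on $V^m(4)$.

Over $\{|v'|\geq5\}$ we have $\Theta(K_0^m)=K_1^m$. The same holds wherever the $V$ coordinate lies outside the supports of the $H_t$. Since $w'$ is bounded on both Lagrangians, $\Theta(K_0^m)$ and $K_1^m$ agree outside a compact set.

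The cotangent lift of polar coordinates, with $r=\log|\hat v|$, identifies
\[
V^m\setminus A^m=X'\times T^*\bR,\qquad X'=X\times T^*S^k.
\]
Under this identification $K_i^m\setminus A^m$ is a collared Lagrangian with base $L_i\times S^k$, cylindrical over $\{r<\log4\}$. It is compressible by Theorem \ref{engulfing} and property (i), with $(b,a)=(-1,\log2)$. By property (ii), $\Theta(K_0^m)\setminus A^m$ is compressible too.

Lemma \ref{factor} now gives a compressible concordance from $L_0\times S^k$ to $L_1\times S^k$. It is invertible by Lemma \ref{invertible}. By Lemma \ref{circle}, the Lagrangians $L_0\times S^k\times S^1$ and $L_1\times S^k\times S^1$ are Hamiltonian isotopic. This holds for every $k\geq N+2d$.
\end{proof}

\appendix
\section{Overview of related work}\label{ap}

\subsection{Invariants from generating families}
The homotopy lifting property is due to Sikorav \cite{Si87} and Chekanov \cite{C96}. Eliashberg and Gromov \cite{EG98} used it to bring pseudo-isotopy theory into Lagrangian and Legendrian topology. This circle of ideas produced the Legendrian Turaev torsion of \cite{AI}, which was the starting point of the present work, and the tube torsion of \'Alvarez-Gavela, Igusa and Sullivan \cite{AIS}. For nearby Lagrangians it gave the constraints on the Gauss map and the normal invariant in \cite{K18, ACGK, AACK}, and then the counterexample \cite{OAI}. Generating functions have also been applied to Lagrangian intersections in Liouville manifolds by Fredrich \cite{F26}.

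Courte and Shende \cite{CS26} classify the generating families of a given Legendrian. Theorems \ref{converse} and \ref{twisted} address the complementary question of how far the Lagrangian is determined by the behavior of its family at infinity. Embeddedness of the Lagrangian is essential to our argument, through Lemmas \ref{straight} and \ref{liouville}. We make no claim about Legendrians with Reeb chords, such as the mesh Legendrians of \cite{AI}.

\subsection{Engulfing and pseudo-isotopy theory}
The plan of our proof comes from differential topology. Mazur \cite{M61} proved his stable equivalence theorem by nesting two thickenings inside each other. Engulfing and invertible cobordisms are treated by Stallings \cite{St65}. Lemma \ref{circle} is the Lagrangian form of the classical fact that invertibly cobordant manifolds become diffeomorphic after multiplication by a circle; compare Mather's trick \cite{M65}.

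In symplectic topology, Liouville flows were used to adapt Mazur's argument by Eliashberg and Gromov \cite{EG91}. Related ideas appear in Courte's work on symplectizations \cite{Co14} and in the stabilization theorem of Eliashberg, Ogawa and Yoshiyasu \cite{EOY21}. The link between engulfing and Lagrangian intersections was studied by Laudenbach \cite{L95}. Courte and Ekholm \cite{CE18} found an earlier instance of unknotting after stabilization, for Legendrian spheres built from Lagrangian disks. Step (2) of Lemma \ref{spine} is an elementary case of Gromov's flexibility for symplectic embeddings of high codimension \cite{G86}. What Theorem \ref{engulfing} adds is engulfing relative to both a Lagrangian and a coisotropic slice, after a stabilization which is independent of the compact set.

Finally, Biran and Cornea conjectured that every exact Lagrangian cobordism is Hamiltonian isotopic to a suspension, which would make its ends Hamiltonian isotopic. Su\'arez \cite{Su17} showed, under topological hypotheses, that such a cobordism is smoothly a product. In the case of closed exact Lagrangians in a Liouville manifold, Theorem \ref{hcobordism} turns that smooth conclusion into a stable Hamiltonian isotopy between the ends.

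\end{document}
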